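# The sharp constant for sums of linear transformations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L_1,\dots,L_k$ be irreducible, coprime integer matrices. We prove that the minimum of $|L_1A+\dots+L_kA|$ over $n$-element sets $A\subset\mathbb Z^d$ is $(H+o(1))n$, where $H$ is the best constant in the same problem for volumes of compact sets in $\mathbb R^d$. The matrices need not commute, and all of them may be singular. We extend the result to every field of characteristic zero and bound $H$ on both sides using Schatten norms. We also determine when Bukh's conjectured constant is sharp, and show that $H$ can be transcendental.

## 1. Introduction

For a family $L=(L_1,\dots,L_k)$ of $d\times d$ matrices over a field $F$, write
$$\Phi(A)=L_1A+\dots+L_kA,\qquad m_L(n)=\min\{|\Phi(A)|:A\subset F^d,\ |A|=n\}.$$
For integer matrices we take $F=\mathbb Q$; by scaling, it suffices to consider $A\subset\mathbb Z^d$.

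Following [2], a nonzero family is *irreducible* if $\dim\Phi(U)>\dim U$ for every subspace $0\ne U\ne F^d$. An integer family is *coprime* if $|\det P\det Q|\ge1$ whenever $P,Q\in \mathrm{GL}_d(\mathbb Q)$ and all $PL_iQ$ are integral.

### Previous results

Bukh [1] found the asymptotics of $m_L(n)$ for integers, the case $d=1$. His conjecture in higher dimensions, as corrected by Conlon and Lim [2], says that irreducible coprime families satisfy
$$m_L(n)\ge\kappa_0(L)^d\,n-o(n),\qquad \kappa_0(L)=\sum_i|\det L_i|^{1/d}.$$

- Conlon and Lim [2] proved this for $k=2$.
- Lopez Bruch, Jing and Mudgal [3] proved it when the family splits into irreducible coprime pairs. They also proved $m_L(n)\ge k^dn-O(n^{1-\delta})$ for irreducible families of invertible matrices over $\mathbb Q$ or $\mathbb R$.
- Yan [4] recently proved the full conjecture, with error $O(n^{1-1/d})$.

However, $\kappa_0^d$ is usually not the true constant. Building on work of Krachun and Petrov [5], Conlon and Lim [6] found the true constant for *pre-commuting* families, those for which the $PL_i$ commute for some invertible $P$. This covers $k=2$ and sums of algebraic dilates. The general case remained open.

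### New results

For a real family, define
$$H(L)=\inf\left\{\frac{\operatorname{vol}\Phi(K)}{\operatorname{vol}K}:K\subset\mathbb R^d\text{ compact},\ \operatorname{vol}K>0\right\}.$$
Note that $H(PLQ)=|\det P\det Q|\,H(L)$.

**Theorem 1.** *Every irreducible, coprime integer family satisfies $m_L(n)=(H(L)+o(1))n$.*

Now let $F$ have characteristic zero. Call a nonzero finite-dimensional $\mathbb Q$-subspace $U\subseteq F^d$ *critical* if $\dim_{\mathbb Q}\Phi(U)=\dim_{\mathbb Q}U$.

**Theorem 2.** *Let $L$ be irreducible over $F$. If there is no critical subspace, then $m_L(n)/n\to\infty$. Otherwise, let $U$ be a minimal critical subspace. In suitable bases, the maps $L_i:U\to\Phi(U)$ form an irreducible coprime integer family $L'$, and*
$$m_L(n)=m_{L'}(n)=(H(L')+o(1))n.$$

For a real matrix $M$ with singular values $s_j$, put $\|M\|_p=(\frac1d\sum_j s_j^p)^{1/p}$. For $p=1,2$ define
$$\kappa_p(L)=\inf_{P,Q\in \mathrm{SL}_d(\mathbb R)}\sum_i\|PL_iQ\|_p .$$

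**Theorem 3.** *Every real family satisfies $\kappa_0\le\kappa_1\le H^{1/d}\le\kappa_2\le\sqrt d\,\kappa_1$.*

The bound $\kappa_1\le H^{1/d}$ strengthens the Brunn–Minkowski bound $\kappa_0\le H^{1/d}$, and it remains informative for singular matrices.

**Corollary 4.**

**(a)** *For an irreducible coprime family, Bukh's constant $\kappa_0^d$ is sharp if and only if there are $P,Q\in\mathrm{GL}_d(\mathbb R)$ making every $PL_iQ$ a scalar multiple of an orthogonal matrix.*

**(b)** *For the three skew-symmetric matrices $E_{ab}-E_{ba}$, $1\le a<b\le3$, we have $m_L(n)=(8+o(1))n$.*

**(c)** *There is an irreducible coprime family of six integer $4\times4$ matrices for which $m_L(n)/n$ tends to the transcendental number $324\pi/(4\pi-3\sqrt3)$.*

The family in (b) is a test case for the non-commuting problem raised by Conlon and Lim [6]. Part (c) shows that their algebraic formula for the constant has no analogue in general.

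We obtain no rate for the $o(1)$ terms. We also do not know whether convex sets suffice in the definition of $H$.

### Method and conventions

The main tool is a marriage theorem for flags (§2). It shows that no congruence or Bohr-set structure can beat the Euclidean constant (§§3–4). It also shows that extremal sets have small doubling, even when every $L_i$ is singular (§5), so they can be moved into a box (§6).

We use the Plünnecke–Ruzsa inequality, Ruzsa's covering lemma, Freiman's theorem and Minkowski's second theorem as in [7]. We also use the classical inequalities of Brunn–Minkowski, Urysohn and Riesz. Shannon entropy is denoted by $h$.

An irreducible family with only one nonzero member has $d=1$, and Theorems 1 and 2 are then trivial. We exclude this case from their proofs. Every other irreducible family satisfies
$$\sum_{i\ne j}L_iF^d=F^d\qquad\text{for every }j. \tag{1}$$
This is clear for $d=1$. For $d\ge2$, if the left side lay in a hyperplane $W$, a $(d-1)$-dimensional subspace of $L_j^{-1}W$ would contradict irreducibility.

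## 2. A marriage theorem for flags

Linear maps $L_i:V\to W$ satisfy *Hall's condition* if $\dim V=\dim W<\infty$ and $\dim\Phi(U)\ge\dim U$ for all subspaces $U$. Irreducible families satisfy it.

A *matching* for homomorphisms $L_i:G\to G'$ of abelian groups consists of chains of subgroups
$$0=G_0\le\dots\le G_r=G,\qquad 0=G'_0\le\dots\le G'_r=G',$$
a permutation $\sigma$ of $\{1,\dots,r\}$, and indices $i_1,\dots,i_r$. We require that $L_{i_j}$ maps $G_j$ into $G'_{\sigma(j)}$, maps $G_{j-1}$ into $G'_{\sigma(j)-1}$, and induces an isomorphism
$$G_j/G_{j-1}\to G'_{\sigma(j)}/G'_{\sigma(j)-1}.$$

**Theorem 5.** *Over any field, linear maps satisfying Hall's condition have a matching by chains of subspaces.*

The proof is in the spirit of Langton's semistable reduction and Weist's passage to covering quivers, but uses neither.

*Proof.* We prove a more general statement. A *network* is a finite bipartite multigraph with finite-dimensional spaces $V_x$ at its left vertices and $W_y$ at its right vertices, and a linear map $L_e:V_x\to W_y$ on each edge $e=xy$. We require $\sum_x\dim V_x=\sum_y\dim W_y=:D$ and
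$$\sum_y\dim\Big(\sum_{e=xy}L_eU_x\Big)\ge\sum_x\dim U_x\qquad\text{for all subspaces }U_x\le V_x. \tag{2}$$
We claim that every network has a matching. This means a chain in each vertex space, and a bijection between the nonzero successive quotients on the two sides, such that each pair is identified as above by some edge map.

Delete vertices with zero spaces, together with their edges, so that at most $2D$ vertices remain. Induct lexicographically on $(D,-\#\text{vertices},\#\text{edges})$. The case $D=0$ is trivial. By (2) there are no isolated vertices, so there is a leaf or a cycle, possibly of length two.

*A left leaf $x$, with edge $e=xy$.* By (2), $L_e$ is injective. Delete $x$ and replace $W_y$ by $W_y/L_eV_x$. Taking $U_x=V_x$ in (2) shows that the result is a network. Lift its matching, and pair $V_x$ with $L_eV_x$.

*A right leaf $y$, with edge $e=xy$.* Applying (2) to the full spaces shows that $L_e$ is surjective. Delete $y$ and replace $V_x$ by $\ker L_e$. The result is a network. Extend its matching by pairing $V_x/\ker L_e$ with $W_y$.

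*A cycle.* Put $c_e=1$ on one edge of the cycle and $c_e=0$ on all other edges. Consider increasing filtrations $(V_x^t)_{t\in\mathbb Z}$ that equal $0$ for very negative $t$ and $V_x$ for large $t$. They induce filtrations of the same kind on the right:
$$W_y^t=\sum_{e=xy}L_eV_x^{t-c_e}.$$
Put $v_t=\sum_x\dim V_x^t$, $w_t=\sum_y\dim W_y^t$ and $\Psi=\sum_t(w_t-v_t)$. By (2), $w_t\ge v_{t-1}$, so the integer $\Psi$ is at least $-D$. Choose filtrations minimising $\Psi$.

Form a new graph with spaces $V_x^t/V_x^{t-1}$ at vertices $(x,t)$ and $W_y^t/W_y^{t-1}$ at vertices $(y,t)$. Each $L_e$ induces edges from $(x,t)$ to $(y,t+c_e)$.

To check (2), write a choice of subspaces as $\widetilde V_x^t/V_x^{t-1}$. The $\widetilde V_x^t$ again form filtrations, and the images at $(y,t)$ span $\widetilde W_y^t/W_y^{t-1}$. The left side of (2) minus the right side is therefore
$$\sum_t(\widetilde w_t-w_{t-1})-\sum_t(\widetilde v_t-v_{t-1})=\widetilde\Psi-\Psi\ge0.$$

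After deleting zero spaces, we have a network with the same $D$ and at least as many vertices. If it has equally many, each old vertex $z$ has exactly one surviving copy $(z,t_z)$. An edge $e=xy$ then survives only if $t_y=t_x+c_e$. This cannot hold all around the cycle, so there are fewer edges.

By induction the new network has a matching. Lifting its chains to refinements of the filtrations gives a matching of the original network. ∎

**Lemma 6.** *Suppose the maps $L_i:G\to G'$ have a matching. Let $X,Y$ be finitely supported random variables in $G,G'$. Suppose that, for each $i$, $Y$ has the law of $L_iX+Z_i$ for some $Z_i$ independent of $X$. Then $h(Y)\ge h(X)$. In particular, $|\Phi(A)|\ge|A|$ for finite $A\subseteq G$.*

*Proof.* Fix $j$, put $l=\sigma(j)$ and $i=i_j$, and realise $Y$ as $L_iX+Z_i$. The pair $(Z_i,\,X\bmod G_j)$ determines $Y\bmod G'_l$. Given this pair, $Y\bmod G'_{l-1}$ determines $X\bmod G_{j-1}$. Hence
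$$h(Y\bmod G'_{l-1}\mid Y\bmod G'_l)\ge h(X\bmod G_{j-1}\mid X\bmod G_j).$$
Sum over $j$. For the last claim, take $Y=\sum L_iX_i$ with the $X_i$ independent and uniform on $A$. ∎

The next lemma plays the role of the lattice densities of [6]. It is a set-valued strengthening of $|\Phi(S)|\ge|S|$, which Yan [4] proved for coprime families modulo an integer.

**Lemma 7.** *Suppose $G,G'$ are finite and the maps $L_i:G\to G'$ have a matching. There are maps $\alpha,\beta$ from subsets of $G,G'$, respectively, to subsets of $\mathbb Z_{>0}^r$ that preserve inclusion and cardinality and satisfy*
$$\beta(L_1S_1+\dots+L_kS_k)\supseteq\alpha(S_1)\cap\dots\cap\alpha(S_k).$$

*Proof.* For $\omega\in\mathbb Z_{>0}^r$, call a nonempty $T\subseteq G$ *$\omega$-rich* if $T\cap(t+G_j)$ meets at least $\omega_j$ cosets of $G_{j-1}$, for all $t\in T$ and all $j$. Let $\alpha(S)$ be the set of $\omega$ for which $S$ has an $\omega$-rich subset. Define $\beta$ in the same way, imposing the threshold $\omega_j$ at level $\sigma(j)$.

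We have $(\omega',\omega_r)\in\alpha(S)$ exactly when at least $\omega_r$ cosets of $G_{r-1}$ contain an $\omega'$-rich subset of $S$. Summing over $\omega'$ and inducting on $r$ gives $|\alpha(S)|=|S|$. The same argument applies to $\beta$.

Finally, let $T_i\subseteq S_i$ be $\omega$-rich, and let $y=\sum L_it_i$ with $t_i\in T_i$. For $i=i_j$, vary the $i$th summand over $T_i\cap(t_i+G_j)$. This gives points of $y+G'_{\sigma(j)}$ in at least $\omega_j$ cosets of $G'_{\sigma(j)-1}$. So $\sum L_iT_i$ is rich in the required sense. ∎

## 3. Compact factors do not lower the constant

We use coprimality only through the following property:

**(P)** For every prime $p$, the reduction of $L$ modulo $p$ satisfies Hall's condition.

To see that coprimality implies (P), let $Q\mathbb Z^d$ and $P^{-1}\mathbb Z^d$ be the preimages of $U\le\mathbb F_p^d$ and of $\Phi(U)$. Then all $PL_iQ$ are integral, and $|\det P\det Q|=p^{\dim\Phi(U)-\dim U}$.

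Let $G$ be a compact metrisable abelian group. Integer matrices act on $\mathcal X=\mathbb R^d\times G^d$. Write $\operatorname{vol}$ for the product of Lebesgue measure and Haar probability measure.

**Proposition 8.** *Assume (P). Let $E,E'\subseteq\mathcal X$ be Borel sets of finite measure such that $\sum L_ix_i\in E'$ for almost every $(x_1,\dots,x_k)\in E^k$. Then $\operatorname{vol}E'\ge H(L)\operatorname{vol}E$.*

*Proof.* In Steps 1 and 2 we assume that $E$ is compact and $E'=\Phi(E)$.

*Step 1: finite $G$.* A composition series of $G$ gives an $L$-invariant chain in $G^d$ with quotients of the form $\mathbb F_p^d$. Apply Theorem 5 to each quotient and concatenate the chains. This gives a matching on $G^d$.

Take $\alpha,\beta$ from Lemma 7. Writing $E_x$ for the fibre over $x\in\mathbb R^d$, put
$$K_\omega=\{x:\omega\in\alpha(E_x)\},\qquad K'_\omega=\{y:\omega\in\beta(E'_y)\}.$$
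These are finite unions of finite intersections of compact slices, so they are compact. Lemma 7 gives $\Phi(K_\omega)\subseteq K'_\omega$. Therefore
$$|G|^d\operatorname{vol}E'=\sum_\omega\operatorname{vol}K'_\omega\ge H\sum_\omega\operatorname{vol}K_\omega=H\,|G|^d\operatorname{vol}E.$$

*Step 2: general $G$.* First let $G=\mathbb T^r\times C$ with $C$ finite. Put $G_q=(\frac1q\mathbb Z/\mathbb Z)^r\times C$, let $I_q$ be the cube $[0,1/q]^{rd}$ in the torus factor of $\mathcal X$, and set
$$E_q=(E+I_q)\cap(\mathbb R^d\times G_q^d).$$
Then $E\subseteq E_q-I_q$. Step 1, applied to $G_q$, gives
$$\operatorname{vol}(\Phi(E_q)-I_q)\ge H\operatorname{vol}(E_q-I_q)\ge H\operatorname{vol}E.$$
For large $q$ the set on the left lies in any given neighbourhood of $\Phi(E)$. The claim follows by outer regularity.

For arbitrary $G$, every neighbourhood of $0$ contains a closed subgroup $N$ with $G/N$ of the form just treated. Thus $\operatorname{vol}(\Phi(E)+N^d)\ge H\operatorname{vol}E$, and outer regularity applies again.

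*Step 3: general $E,E'$.* Let $u_{t,1},\dots,u_{t,k}$ be independent and uniform on a neighbourhood of $0$ in $\mathcal X$ that shrinks to $0$ as $t\to\infty$. Put
$$\phi_t(x)=\mathbb P(x+u_{t,1}\in E),\qquad \psi_t(y)=\mathbb P\Big(y+\sum_i L_iu_{t,i}\in E'\Big).$$
These converge to $1_E$ and $1_{E'}$ in $L^1$, hence almost everywhere after passing to a subsequence. Let $E_0=\{x\in E:\phi_t(x)\to1\}$. For all $x_i\in E_0$, the hypothesis gives
$$\psi_t\Big(\sum_i L_ix_i\Big)\ge\prod_i\phi_t(x_i)\to1.$$
So $\Phi(E_0)$ lies in $\{\psi_t\to1\}$, a set of measure $\operatorname{vol}E'$. Apply Step 2 to compact subsets of $E_0$. ∎

## 4. Dense subsets of boxes

The next proof uses a limiting form of arithmetic regularity, in the spirit of work of Green and Szegedy.

**Proposition 9.** *Let $L$ be an integer family satisfying (P) and (1). Let $A_n\subseteq[-N_n,N_n]^d\cap\mathbb Z^d$, where $N_n\to\infty$ and $N_n^d=O(|A_n|)$. Then $\liminf|\Phi(A_n)|/|A_n|\ge H(L)$.*

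*Proof.* It suffices to prove the bound along an arbitrary nonprincipal ultrafilter. All limits in $n$, and the phrase "most $n$", refer to this ultrafilter. Write $N=N_n$ and $\widehat\nu(\theta)=\sum_x\nu(x)e^{2\pi i x\cdot\theta}$. Define measures on $\mathbb Z^d$ by
$$\mu_n=N^{-d}1_{A_n},\qquad\eta_n=N^{-d}1_{\Phi(A_n)},\qquad\rho_n=(L_1)_*\mu_n*\dots*(L_k)_*\mu_n.$$
Let $\rho_{n,j}$ be the same convolution with the $j$th factor omitted.

*Step 1: few frequencies matter.* By (1), the equation $\sum_{i\ne j}L_ia_i=y$ has $O(N^{d(k-2)})$ solutions in the box. So $\rho_{n,j}$ and $\rho_n$ are pointwise $O(N^{-d})$. Parseval's identity gives
$$N^d\int_{\mathbb T^d}|\widehat\nu|^2=O(1)\qquad\text{for }\nu=\rho_{n,j},\ \rho_n,\ \eta_n. \tag{3}$$

Let $\Sigma_n(\varepsilon)=\{\theta:|\widehat\rho_n(\theta)|\ge\varepsilon^k\}$. Outside this set, some factor $\widehat\mu_n(L_j^T\theta)$ has modulus less than $\varepsilon$, so $|\widehat\rho_n|\le\varepsilon\sum_j|\widehat\rho_{n,j}|$. By Cauchy–Schwarz,
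$$N^d\int_{\mathbb T^d\setminus\Sigma_n(\varepsilon)}|\widehat\rho_n\widehat\eta_n|=O(\varepsilon). \tag{4}$$
Since $\widehat\rho_n$ is $O(N)$-Lipschitz, (3) bounds the size of any $1/N$-separated subset of $\Sigma_n(\varepsilon)$. Hence $\Sigma_n(\varepsilon)$ is covered by $O_\varepsilon(1)$ cubes of radius $1/N$.

Let $\Gamma$ be the group of sequences in $\mathbb T$, modulo equality for most $n$. Its subgroup $\Gamma_0$ of sequences of size $O(1/N_n)$ is divisible, so $\Gamma=\Gamma_0\oplus\Gamma_1$ for some $\Gamma_1$. Decompose the centres of the cubes accordingly. We obtain a finite set $S_\varepsilon\subset\Gamma_1^d$ and a number $R_\varepsilon$ such that, for most $n$,
$$\Sigma_n(\varepsilon)\subseteq\bigcup_{\gamma\in S_\varepsilon}\big(\gamma_n+N^{-1}[-R_\varepsilon,R_\varepsilon]^d\big). \tag{5}$$

Let $\Delta\le\Gamma_1$ be the countable discrete group generated by the coordinates of $S_1,S_{1/2},S_{1/3},\dots$. Every nonzero $\gamma\in\Delta$ satisfies $N_n\|\gamma_n\|\to\infty$. Let $G$ be the dual of $\Delta$, and let $\mathcal X=\mathbb R^d\times G^d$.

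*Step 2: limit measures.* Let $\nu_n$ be nonnegative measures of bounded mass on $\mathbb Z^d$, supported in boxes $[-MN,MN]^d$ with $M$ fixed. The function
$$(\xi,\gamma)\mapsto\lim\widehat\nu_n(\xi/N+\gamma_n)$$
on $\mathbb R^d\times\Delta^d$ is positive definite and Lipschitz in $\xi$. By Bochner's theorem it is the Fourier transform of a measure on $\mathcal X$, which we call the limit of $\nu_n$.

This operation preserves limiting mass. It is additive, and hence monotone. It commutes with convolution and with push-forward by integer matrices.

Summing geometric series shows that $N^{-d}$ times counting measure on $[-MN,MN]^d\cap\mathbb Z^d$ has as its limit $\operatorname{vol}$ restricted to $[-M,M]^d\times G^d$. By monotonicity, the limits of $\mu_n,\eta_n,\rho_n$ have bounded, compactly supported densities $f,g,r$, with $f,g\le1$.

The measure with density $r$ is the push-forward of the measure with density $f^{\otimes k}$ under $(x_i)\mapsto\sum L_ix_i$. So Proposition 8 applies to $\{f>0\}$ and $\{r>0\}$, giving
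$$\operatorname{vol}\{r>0\}\ge H\operatorname{vol}\{f>0\}\ge H\int f. \tag{6}$$

*Step 3: $g=1$ almost everywhere on $\{r>0\}$.* Since $\rho_n$ is supported on $\Phi(A_n)$, its mass equals $N^d\int\widehat\rho_n\overline{\widehat\eta_n}$.

Let $1/\varepsilon$ be an integer, let $S\subset\Delta^d$ be a finite set containing $S_\varepsilon$, and let $R\ge R_\varepsilon$. The cubes $\gamma_n+N^{-1}[-R,R]^d$ with $\gamma\in S$ are disjoint for most $n$. By (4), (5) and equicontinuity in $\xi$,
$$\int r=\sum_{\gamma\in S}\int_{[-R,R]^d}\widehat r(\xi,\gamma)\overline{\widehat g(\xi,\gamma)}\,d\xi+O(\varepsilon),$$
with an implied constant independent of $S$ and $R$. Let $S$ and $R$ exhaust, apply Plancherel's theorem, and let $\varepsilon\to0$. This gives $\int r=\int rg$, which proves the assertion because $g\le1$.

Together with (6), we obtain
$$\lim N^{-d}|\Phi(A_n)|=\int g\ge H\int f=H\lim N^{-d}|A_n|.$$
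The last limit is positive, so the proposition follows. ∎

## 5. Small doubling and approximate invariance

In this section $F$ has characteristic zero, $V=F^d$, and $L$ is irreducible. We assume
$$|A|=n,\qquad B=\Phi(A),\qquad |B|\le Cn.$$
Implied constants may depend on $L$ and $C$. By Lemma 6, $|B|\ge n$.

**Proposition 10.** *We have $|B+B|\le C^{2dk(k+1)}|B|$ and $|A-A|\le|B-B|=O(n)$.*

*Proof.* Let the $X_i$ be independent and uniform on $A$. Put $Y=\sum_i L_iX_i$ and $Y_j=\sum_{i\ne j}L_iX_i$. We first show that
$$(d-1)h(Y)+h(Y_j)\ge d\log n. \tag{7}$$

For each $(i,a,b)$ with $(i,a)\ne(j,d)$, consider the map $V^d\to V^d$ that puts $L_ix_b$ in position $a$ and zero elsewhere. Given $U\le V^d$, let $U'$ be the sum of its $d$ coordinate projections, and put $u=\dim U'$. The images of $U$ span
$$\Phi(U')^{d-1}\times\sum_{i\ne j}L_iU'.$$
This space has dimension at least $du\ge\dim U$. Indeed, for $0<u<d$ we have $(d-1)(u+1)\ge du$, and for $u=d$ we use (1).

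So these maps have a matching. Apply Lemma 6 to a uniform element of $A^d$ and to a vector whose independent entries are $d-1$ copies of $Y$ followed by one copy of $Y_j$. This proves (7). In particular, $h(Y_j)\ge\log n-(d-1)\log C$.

We use the Kaimanovich–Vershik inequality [8]: for independent $U_1,U_2,U_3$,
$$h(U_1+U_2+U_3)-h(U_1+U_2)\le h(U_2+U_3)-h(U_2).$$
For any independent $Z$ supported on $L_jA$, the variable $Y_j+Z$ is supported on $B$. Hence
$$h(Y+Z)-h(Y)\le h(Y_j+Z)-h(Y_j)\le c:=d\log C. \tag{8}$$

Choose possibly dependent variables $Z_1,\dots,Z_{2k}$, with $Z_j,Z_{k+j}\in L_jA$, whose sum $Z$ is uniform on $B+B$. Let $Y^{(1)},\dots,Y^{(2k)}$ be copies of $Y$, independent of each other and of the $Z_l$, and let $S$ be their sum.

We obtain $S$ from $Y$ by adding fewer than $2k^2$ independent terms, each supported on some $L_jA$. By Kaimanovich–Vershik and (8), $h(S)\le\log|B|+2k^2c$. The data processing inequality for mutual information gives
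$$\begin{aligned}h(S+Z)-h(S)=I(S+Z;Z)&\le I\big((Y^{(l)}+Z_l)_l;(Z_l)_l\big)\\&\le\sum_l\big(h(Y^{(l)}+Z_l)-h(Y^{(l)})\big)\le2kc.\end{aligned}$$
Since $\log|B+B|=h(Z)\le h(S+Z)$, the first claim follows. The second follows from Plünnecke–Ruzsa and Lemma 6, because $\Phi(A-A)=B-B$. ∎

We next attach an algebra to $L$, using a standard theorem on non-commutative rank [9]:

*Over an infinite field, if $L$ satisfies Hall's condition, then for some $s$ there are $s\times s$ matrices $M_i$ such that $T=\sum M_i\otimes L_i$ is invertible on $V^s$.*

Since $\det T$ is a nonzero polynomial in the entries of the $M_i$, we may fix integral $M_i$. Let $S_{ab}$ be the $d\times d$ blocks of $T^{-1}$. Let $\mathcal R$ be the unital $\mathbb Q$-algebra generated by the matrices $S_{ab}L_i$. Two facts are immediate:

- **(R1)** Every $\mathbb Q$-subspace $U\le V$ satisfies $T(U^s)\subseteq\Phi(U)^s$, with equality if and only if $U$ is $\mathcal R$-invariant. In particular, the only invariant $F$-subspaces are $0$ and $V$.
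- **(R2)** We have $\sum_i L_ix_i=0$ if and only if $\sum_iS_{ab}L_ix_i=0$ for all $a,b$.

Write $X\prec Y$ if $X$ is covered by $O(1)$ translates of $Y$. Put $D=A-A$.

**Lemma 11.** *We have $D+D\prec D$, and $MD\prec D$ for each fixed $M\in\mathcal R$.*

*Proof.* Ruzsa's covering lemma says that $|X+Y|=O(|Y|)$ implies $X\prec Y-Y$. Put $D'=B-B$. Proposition 10 and Plünnecke–Ruzsa give $D+D\prec D$ and $D'+D'\prec D'$.

Since the $M_i$ are integral, $|(D')^s+T(A^s)|=O(n^s)=O(|T(A^s)|)$. Hence $(D')^s\prec T(D^s)$, and so $S_{ab}D'\prec D$. As $L_iD\subseteq D'$, the claim holds for the generators of $\mathcal R$.

The claim is preserved by sums, differences and products. For a positive integer $q$, the dilate $q\cdot A$ satisfies $|D+q\cdot A|=O(n)$. Thus $D\prec q\cdot D$, and the claim also holds for $M=q^{-1}I$. ∎

## 6. A model in a box

When some $L_i$ is invertible, the next proposition is due to Yan [4, Lemma 3.4], following [6]. Given Lemma 11, essentially the same geometry of numbers applies in general.

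**Proposition 12.** *In the setting of §5 with $F=\mathbb Q$, there is $A'\subseteq[-N,N]^d\cap\mathbb Z^d$ with $|A'|=n$, $|\Phi(A')|\le|\Phi(A)|$ and $N^d=O(n)$.*

*Proof.* Assume $0\in A$ and $n\ge2$. Let $\mathcal O=\mathcal R\cap\mathrm{Mat}_d(\mathbb Z)$, and fix a $\mathbb Z$-basis $(b_l)$ of $\mathcal O$. A *model* consists of:

- an $\mathcal R$-module $E$ of dimension $O(1)$ over $\mathbb Q$, with a full $\mathcal O$-invariant lattice $\Lambda$;
- a norm on $E\otimes\mathbb R$ with $\|Mx\|\le\|M\|_{\rm op}\|x\|$ for $M\in\mathcal R$;
- an $\mathcal R$-linear map $\pi:E\to V$.

Writing $\Lambda_t=\{x\in\Lambda:\|x\|\le t\}$, we require that $\Lambda_1$ spans $E$, that $A\subseteq\pi(\Lambda_1)$, and that $|\pi(\Lambda_1)|=O(n)$. By the usual packing argument, $\Lambda_t\prec\Lambda_1$ for $t=O(1)$.

*Step 1: a model exists.* By Freiman's theorem,
$$A\subseteq P=\Big\{\sum_{j\le r}n_jg_j:|n_j|\le N_j\Big\},$$
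with $r=O(1)$, $N_j\ge1$ and $\prod N_j=O(n)$. Since $|P+A|=O(n)$, we have $P\prec D$. Put $c=\max_l\|b_l\|_{\rm op}\ge1$ and take
$$E=\mathcal R^r,\qquad\Lambda=\mathcal O^r,\qquad\|x\|=\max_j\frac{\|x_j\|_{\rm op}}{cN_j},\qquad\pi(x)=\sum_j x_jg_j.$$
Lemma 11 gives $\pi(\Lambda_1)\prec\sum_l b_lP\prec D$. The other requirements are clear.

*Step 2: lifting relations.* Fix a positive integer $q$ with all $qS_{ab}L_i\in\mathcal O$, and put
$$t=2+2\max_{a,b}\sum_i\|qS_{ab}L_i\|_{\rm op}.$$
If $\ker\pi$ contains a nonzero $z\in\Lambda_t$, pass to $E/\mathcal Rz$, with the image lattice and the quotient norm. The space $\mathcal Rz$ is spanned by the lattice vectors $b_lz$, which have norm $O(1)$. By rounding coefficients, each quotient lattice point of norm at most $1$ lifts to $\Lambda_{O(1)}$. So the quotient is again a model.

After $O(1)$ such steps, $\Lambda_t\cap\ker\pi=\{0\}$. Then $|\Lambda_1|=O(n)$, and each $a\in A$ has a unique lift $\widetilde a\in\Lambda_1$.

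If $\sum L_i(a_i-a_i')=0$, then $\sum_i qS_{ab}L_i(\widetilde a_i-\widetilde a_i')$ lies in $\Lambda_t\cap\ker\pi$ and so vanishes. By (R2), every $\mathcal R$-linear map $\psi:E\to V$ therefore satisfies $|\Phi(\psi\widetilde A)|\le|\Phi(A)|$. It remains to find such a map that sends $\Lambda_1$ injectively into a small integer box.

*Step 3: coordinates.* By (R1), $V$ is a simple $\mathcal R$-module. The left module $\mathcal R\subseteq V^d$ is therefore a sum of copies of $V$. Fix finitely many $\mathcal R$-linear maps $\theta_l:V\to\mathcal R$ whose images span $\mathcal R$, with $\theta_l(\mathbb Z^d)\subseteq\mathcal O$.

Start with $E_0=0$. Given $E_{j-1}\ne E$, let $z_j$ be a shortest vector of $\Lambda\setminus E_{j-1}$, and put $\lambda_j=\|z_j\|\le1$. For some $l$, the map $J_j(v)=\theta_l(v)z_j$ has image not contained in $E_{j-1}$. By simplicity, $J_j$ is injective and $E_j=E_{j-1}\oplus J_j(V)$ is a direct sum. The process ends with $E_\ell=E$.

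The vectors $J_j(e_a)$ lie in $\Lambda$, have norm $O(\lambda_j)$, and form a basis of $E$. In these coordinates $\Lambda$ contains $\mathbb Z^{d\ell}$, with some index $\tau$. The unit ball $\mathcal B$ contains $c'\Pi$, where $1/c'=O(1)$ and
$$\Pi=\prod_j[-1/\lambda_j,1/\lambda_j]^d.$$
The successive minima with indices $d(j-1)+1,\dots,dj$ are at least $\lambda_j$. Minkowski's second theorem gives $\operatorname{vol}\mathcal B\le\tau^{-1}\operatorname{vol}\Pi$, so $\tau=O(1)$. It also gives $\mathcal B\subseteq O(1)\Pi$, because $\mathcal B$ contains the cone from any of its points over any coordinate section of $c'\Pi$.

For $x\in E$, write $\tau x=\sum_j J_j(u_j(x))$. The maps $u_j$ are $\mathcal R$-linear. On $\Lambda_1$ they are integral and satisfy $\|u_j\|_\infty<q_j/2$, for suitable integers $2\le q_j=O(1/\lambda_j)$. Thus
$$\psi=u_1+q_1u_2+\dots+q_1\cdots q_{\ell-1}u_\ell$$
maps $\Lambda_1$ injectively into $[-N,N]^d\cap\mathbb Z^d$, where $N=\prod q_j$. Finally,
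$$N^d=O(|\mathbb Z^{d\ell}\cap c'\Pi|)=O(|\Lambda_1|)=O(n).\qquad∎$$

## 7. Proofs of Theorems 1 and 2

**Proof of Theorem 1.** The upper bound holds for every integer family. Given a compact set $K$ of positive volume, choose $t$ with $t^d\operatorname{vol}K=n$. The set $A=\mathbb Z^d\cap(tK+[0,1]^d)$ has at least $n$ points, and $\Phi(A)$ lies within bounded distance of $t\Phi(K)$. Hence $|\Phi(A)|\le t^d(\operatorname{vol}\Phi(K)+o(1))$, which gives $\limsup m_L(n)/n\le H(L)$.

In particular, minimising sets satisfy $|\Phi(A)|\le C|A|$ with $C$ fixed. Proposition 12 moves them into boxes of volume $O(n)$, and Proposition 9 gives the lower bound. ∎

We record two consequences for irreducible families.

First, $H(L)\ge1$ for integer $L$, by Lemma 6 and the upper bound.

Second, (P) is equivalent to coprimality. Indeed, the proof above used only (P). If (P) holds and $PLQ$ is integral, then $m_{PLQ}=m_L$ gives $H(L)\le H(PLQ)=|\det P\det Q|H(L)$.

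**Proof of Theorem 2.** By (R1), every finite-dimensional $\mathbb Q$-subspace $U$ satisfies $\dim_{\mathbb Q}\Phi(U)\ge\dim_{\mathbb Q}U$. The critical ones are exactly the nonzero $\mathcal R$-invariant ones.

Suppose $|\Phi(A_n)|\le C|A_n|$ along a sequence with $|A_n|\to\infty$. By Proposition 10 and Freiman's theorem, the sets $D_n=A_n-A_n$ lie in $\mathbb Q$-subspaces of bounded dimension. Let $u$ be the least integer such that, along some subsequence, $D_n\prec U_n$ uniformly for $\mathbb Q$-subspaces $U_n$ of dimension $u$. Clearly $u\ge1$.

Let $M$ be one of the generators of $\mathcal R$. By Lemma 11, $D_n$ splits into $O(1)$ pieces on which both $x$ and $Mx$ are constant modulo $U_n$. Thus $D_n\prec U_n\cap M^{-1}U_n$. Minimality of $u$ forces $MU_n\subseteq U_n$ for all large $n$ in the subsequence. There are finitely many generators, so some $U_n$ is critical. This proves the first assertion.

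Now let $U$ be a minimal critical subspace, hence a simple $\mathcal R$-module. By (R1), $\sum_{c\in F}cU=V$, so $V$ is a direct sum of copies of $U$. Given a finite $A\subset V$, a generic rational combination of the projections is an $\mathcal R$-linear map $\psi:V\to U$ that is injective on $A$. By (R2), $|\Phi(\psi A)|\le|\Phi(A)|$. So $m_L(n)$ is attained inside $U$.

By minimality, the maps $L_i:U\to\Phi(U)$ form an irreducible rational family. Among all choices of bases giving integral matrices $L_i'$, take one that minimises the positive integer $|\det\sum M_i\otimes L_i'|$. Replacing $L'$ by $PL'Q$ multiplies this number by $|\det P\det Q|^s$, so $L'$ is coprime. Apply Theorem 1. ∎

## 8. Proof of Theorem 3

The two outer inequalities are elementary inequalities between means of singular values.

If $K$ is the Euclidean unit ball, $\Phi(K)$ has support function $\sum_i|L_i^Tu|$. Its mean over the unit sphere is at most $\sum_i\|L_i\|_2$. Urysohn's inequality, applied to each family $PLQ$, gives $H^{1/d}\le\kappa_2$.

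It remains to prove $\kappa_1\le H^{1/d}$. Write $|M|=(M^TM)^{1/2}$, and let $\gamma$ be standard Gaussian measure. We use the stochastic method of Borell and Lehec.

**Lemma 13.** *If $\sum|L_i^T|=I$ and $\sum|L_i|\preceq aI$, then $\gamma(\Phi(K))\ge\gamma(K)^a$ for every compact $K$.*

*Proof.* Let $W$ be a standard Brownian motion in $\mathbb R^d$. The Boué–Dupuis formula [10, Theorem 9] states that, for bounded Borel $f$,
$$\log\int e^f\,d\gamma=\sup_u\mathbb E\Big[f\Big(W_1+\int_0^1u_t\,dt\Big)-\frac12\int_0^1|u_t|^2dt\Big].$$
The supremum is over adapted, square-integrable drifts $u=u(W)$.

Fix such a drift and let $X=W_1+\int u$. Write $L_i=O_i|L_i|$ with $O_i$ orthogonal, so that $L_iO_i^T=|L_i^T|$. Put
$$u^i=u(O_i^TW),\qquad X_i=O_i^TW_1+\int u^i,\qquad v=\sum_i L_iu^i.$$
Each pair $(X_i,u^i)$ has the law of $(X,u)$, and $\sum L_iX_i=W_1+\int v$.

For a unit vector $y$, Cauchy–Schwarz and $\sum|L_i^T|=I$ give
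$$\langle y,v\rangle^2=\Big(\sum_i\big\langle|L_i|^{1/2}O_i^Ty,\ |L_i|^{1/2}u^i\big\rangle\Big)^2\le\sum_i\langle u^i,|L_i|u^i\rangle.$$
Since the $u^i$ all have the law of $u$, it follows that $\mathbb E\int|v|^2\le a\,\mathbb E\int|u|^2$. Also,
$$\mathbb P\Big(\sum L_iX_i\notin\Phi(K)\Big)\le k\,\mathbb P(X\notin K).$$
Take $f=-\lambda1_{K^c}$ and $g=-(a\lambda/k)1_{\Phi(K)^c}$. The formula gives $\log\int e^gd\gamma\ge a\log\int e^fd\gamma$. Let $\lambda\to\infty$. ∎

Applying the lemma to $L/c$ and $\delta K$, and letting $\delta\to0$, shows that
$$\sum|L_i|=\sum|L_i^T|=cI\quad\Longrightarrow\quad H(L)\ge c^d. \tag{9}$$

In general we approach this balanced position by a form of operator scaling. Assume $\kappa_1>0$. Then the images of the $L_i$ span $\mathbb R^d$. For $\varepsilon>0$, the function
$$\sum_i\|PL_iQ\|_1+\varepsilon\log\|Q^{-1}\|_{\rm op}$$
on $\mathrm{SL}_d(\mathbb R)^2$ has compact sublevel sets: the second term controls $Q$, and the first then controls $P$. Take a minimiser $(P,Q)$, and put $c=\sum\|PL_iQ\|_1$ and $M_i=PL_iQ/c$. Both terms are nonnegative, so as $\varepsilon\to0$,
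$$c\to\kappa_1,\qquad\varepsilon\log\|Q^{-1}\|_{\rm op}\to0.$$

For symmetric traceless $Z$, Cauchy–Schwarz for the Hilbert–Schmidt norm gives
$$d\,\|Me^{tZ}\|_1\le\tfrac12\operatorname{tr}|M|+\tfrac12\operatorname{tr}(|M|e^{2tZ})=\operatorname{tr}|M|+t\operatorname{tr}(|M|Z)+O(t^2).$$
Let $S=\sum|M_i|$, which has trace $d$. Comparing $Q$ with $Qe^{tZ}$ gives $|\operatorname{tr}(SZ)|\le(d\varepsilon/c)\|Z\|_{\rm op}$. Taking $Z=S-I$ yields $S=I+O(\varepsilon)$. Varying $P$, which carries no penalty, gives $\sum|M_i^T|=I$ in the same way.

Fix a compact $K$ of positive volume. Put $\delta=\varepsilon/\|Q^{-1}\|_{\rm op}$ and $K_\varepsilon=\delta Q^{-1}K$. This set lies in a ball of radius $O(\varepsilon)$ about $0$, so
$$\gamma(K_\varepsilon)=(1+o(1))(2\pi)^{-d/2}\delta^d\operatorname{vol}K.$$
Lemma 13, applied to the family $(M_i)$, gives
$$(2\pi)^{-d/2}(\delta/c)^d\operatorname{vol}\Phi(K)\ge\gamma\Big(\sum_i M_iK_\varepsilon\Big)\ge\gamma(K_\varepsilon)^{1+O(\varepsilon)}.$$
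Since $\varepsilon\log\delta\to0$, we have $\gamma(K_\varepsilon)^{O(\varepsilon)}\to1$. Hence $\operatorname{vol}\Phi(K)\ge\kappa_1^d\operatorname{vol}K$. ∎

## 9. Proof of Corollary 4

**(a)** If such $P,Q$ exist, then $\kappa_2=\kappa_0$, so $H=\kappa_0^d$.

Conversely, suppose $H=\kappa_0^d$. Since $H\ge1$, we may assume that $L_1$ is invertible. A minimising sequence $P_tLQ_t$ for $\kappa_1$ is bounded, so we may assume that it converges. Because $\kappa_1=\kappa_0$, each limit matrix has all its singular values equal. Thus the matrices $M_i=L_1^{-1}L_i$ satisfy $Q_t^{-1}M_iQ_t\to r_iO_i$, with $r_i\ge0$ and $O_i$ orthogonal. In particular, each word in the $M_i$ has the same trace as the corresponding word in the $r_iO_i$.

The rational algebra generated by the $M_i$ acts faithfully and irreducibly, so it is simple. The form $\operatorname{tr}(XY)$ is therefore nondegenerate on this algebra and on its real span. It follows that $M_i=0$ whenever $r_i=0$.

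The words in the remaining matrices $M_i/r_i$ span the real algebra, and have bounded traces and determinant $\pm1$. By nondegeneracy they are bounded. Their closure is a compact subsemigroup of $\mathrm{GL}_d(\mathbb R)$, hence a compact group, and so is conjugate to a subgroup of $O(d)$. This gives the required $P,Q$.

**(b)** Over any field, $\Phi$ maps the line through $x\ne0$ onto the plane $x^\perp$. It therefore maps every plane onto the whole space. So the family is irreducible and satisfies (P).

We have $\sum|L_i|=\sum|L_i^T|=2I$, so (9) gives $H\ge8$. The cube $[-1,1]^3$ attains equality.

**(c)** Identify $\mathbb Z^4$ with $\mathbb Z[i]^2$, and put
$$\ell_1(x,y)=x,\qquad\ell_2(x,y)=y,\qquad\ell_3(x,y)=i(x+y).$$
Take the six maps $(\ell_j,0)$ and $(0,\ell_j)$. Then $\Phi(U)=Z\times Z$, where $Z=\ell_1U+\ell_2U+\ell_3U$. For a subspace $U$ over $\mathbb Q$ or $\mathbb F_p$,
$$\dim\Phi(U)=2\dim Z\ge\dim\ell_1U+\dim\ell_2U\ge\dim U.$$
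This proves (P). Over $\mathbb Q$, equality forces $U=Z\times Z$, and then $iZ=\ell_3U\subseteq Z$. So $Z$ is $0$ or $\mathbb Q(i)$, and the family is irreducible.

Let $K\subset\mathbb C^2$ be compact with positive volume, and let $\ell_jK$ have area $\pi r_j^2$. Scale so that $r_1+r_2+r_3=3$. By Brunn–Minkowski, $\operatorname{vol}\Phi(K)\ge(9\pi)^2$. By Riesz's rearrangement inequality, $\operatorname{vol}K\le\operatorname{vol}K_r$, where
$$K_r=\{(x,y):|x|\le r_1,\ |y|\le r_2,\ |x+y|\le r_3\}.$$
The function $(\operatorname{vol}K_r)^{1/4}$ is symmetric in $r_1,r_2,r_3$, and it is concave by Brunn–Minkowski. Hence
$$\operatorname{vol}K\le\operatorname{vol}K_{(1,1,1)}=\int_0^1 2\pi t\Big(2\arccos\frac t2-\frac t2\sqrt{4-t^2}\Big)dt=\pi^2-\frac{3\sqrt3}{4}\pi.$$
Both bounds are attained by $K=K_{(1,1,1)}$. Therefore $H=324\pi/(4\pi-3\sqrt3)$, and Theorem 1 completes the proof. ∎

## References

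1. B. Bukh, *Sums of dilates*, Combin. Probab. Comput. 17 (2008), 627–639.
2. D. Conlon and J. Lim, *Sums of linear transformations*, Trans. Amer. Math. Soc.; arXiv:2203.09827.
3. A. Lopez Bruch, Y. Jing and A. Mudgal, *Brunn–Minkowski type estimates for certain discrete sumsets*, arXiv:2409.05638.
4. X.-H. Yan, *Sums of several linear transformations*, arXiv:2612.05519.
5. D. Krachun and F. Petrov, *On the size of $A+\lambda A$ for algebraic $\lambda$*, Mosc. J. Comb. Number Theory 12 (2023), 117–126; and *Tight lower bound on $|A+\lambda A|$ for algebraic integer $\lambda$*, preprint.
6. D. Conlon and J. Lim, *Sums of algebraic dilates*, arXiv:2508.18586.
7. T. Tao and V. Vu, *Additive Combinatorics*, Cambridge University Press, 2006.
8. V. A. Kaimanovich and A. M. Vershik, *Random walks on discrete groups: boundary and entropy*, Ann. Probab. 11 (1983), 457–490.
9. G. Ivanyos, Y. Qiao and K. V. Subrahmanyam, *Constructive non-commutative rank computation is in deterministic polynomial time*, Comput. Complexity 27 (2018), 561–593.
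10. J. Lehec, *Representation formula for the entropy and functional inequalities*, Ann. Inst. Henri Poincaré Probab. Stat. 49 (2013), 885–899; arXiv:1006.3028.
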